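\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{problem}[subsection]{Problem}

\newcommand\Z{\mathbf{Z}}
\newcommand\F{\mathbf{F}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\ord{\operatorname{ord}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{On conjugacy growth for elementary amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F69 (Primary), 20E45, 20F50, 43A07 (Secondary)}

\begin{abstract}
We prove that the conjugacy growth functions of infinite finitely generated elementary amenable groups are, up to equivalence, exactly the nondecreasing functions between $n$ and $2^n$, and that each of them is realized by a group of exponential word growth. This answers a question of Breuillard and Cornulier and disproves a conjecture of Guba and Sapir.
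\end{abstract}

\maketitle

This paper settles Problem 1.3 of ``On conjugacy growth for solvable groups'' by E.~Breuillard and Y.~de Cornulier \cite{BC}.

\section{Introduction}

The conjugacy growth of a finitely generated solvable group is either polynomially bounded or exponential \cite{BC}. We determine what replaces this alternative for elementary amenable groups.

\begin{theorem}\label{main}
For a nondecreasing function $f$ from the positive integers to themselves, the following are equivalent.
\begin{enumerate}
\item $f$ is equivalent to the conjugacy growth function of an infinite finitely generated elementary amenable group.
\item $f$ is equivalent to the conjugacy growth function of a $2$-generated (locally finite)-by-$\Z$ group of exponential word growth.
\item $n\preceq f\preceq 2^n$.
\end{enumerate}
\end{theorem}

Here the \emph{conjugacy growth function} $c_{G,\Sigma}(n)$ of a group $G$ with finite generating set $\Sigma$ counts the conjugacy classes containing an element of length at most $n$. We write $f\preceq g$ if $f(n)\le Cg(Cn)$ for some integer $C$ and all $n\ge1$, and call $f$ and $g$ \emph{equivalent} if $f\preceq g\preceq f$. The equivalence class of $c_{G,\Sigma}$ does not depend on $\Sigma$.

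At the bottom of the range we can describe all the conjugacy classes.

\begin{theorem}\label{linear}
Let $\eta(n)$ be any function tending to infinity. There is a group $G=N\rtimes\Z$ of exponential word growth, generated by a set $\Sigma$ of two elements, such that
\begin{enumerate}
\item $N$ is Hall's universal locally finite group; in particular, elements of $N$ of the same order are conjugate;
\item every coset of $N$ other than $N$ is a single conjugacy class;
\item $2n+1\le c_{G,\Sigma}(n)\le 2n+\eta(n)$ for all large $n$.
\end{enumerate}
\end{theorem}

Hall's group \cite{Hall} is the unique countable locally finite group which contains every finite group and in which isomorphic finite subgroups are conjugate. Note that $2n+1$ is the conjugacy growth function of $\Z$ itself.

Guba and Sapir \cite[Conjecture 2.1]{GS} conjectured that an amenable group of exponential growth has exponential conjugacy growth, and that an amenable group of polynomial conjugacy growth is virtually nilpotent (see \cite{EEL} for a recent mention). This was confirmed by Hull \cite{Hull} for polycyclic groups and by Breuillard and Cornulier \cite{BC} for virtually solvable groups, and the analogous statement holds for linear groups \cite{BCLM}. Problem 1.3 of \cite{BC} asks whether every finitely generated elementary amenable group which is not virtually nilpotent has exponential conjugacy growth. For word growth this is true, by Chou \cite{Chou}, and even uniformly so, by Osin \cite{OsinEA}. Theorem \ref{linear} answers the problem in the negative and refutes both parts of the conjecture.

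The closest earlier result is due to Hull and Osin \cite{HO}, who realized every nondecreasing, at most exponential function as the conjugacy growth of a finitely generated group (up to a finer equivalence than ours). Like Osin's groups with two conjugacy classes \cite{Osin2}, their examples come from small cancellation over relatively hyperbolic groups, a method which is not known to give amenable examples. We borrow their general plan, which is to pass to a limit of groups in which more and more elements become conjugate while a prescribed list of elements is kept apart.

Our approximating groups consist of locally constant functions from a subshift to a finite group, extended by the shift. Each is obtained from the previous one by twisting a generator at widely separated places. The twists are repeated so often that their total effect is trivial, and this makes the elements of a nontrivial coset conjugate. Some of the ingredients are classical. Sparse supports were used to generate large subgroups of wreath products by B.~H.~Neumann and H.~Neumann \cite{NN}, and free actions were used to conjugate finite subgroups by Hall \cite{Hall}. Olshanskii, Osin and Sapir \cite{OOS} built (locally finite)-by-$\Z$ groups by freezing larger and larger finite subgroups. The cocycle of Section \ref{cocycle} is a Fox derivative.

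Our examples have torsion, map onto $\Z$, and are obtained as limits, so we leave the following open.

\begin{problem}
Does an infinite finitely generated amenable group always have at least linear conjugacy growth? Can an elementary amenable group of exponential word growth and subexponential conjugacy growth be torsion-free, or finitely presented?
\end{problem}

\section{Proof of the main theorems}\label{proofs}

In this section we deduce both theorems from two elementary lemmas, proved in Section \ref{general}, and from Proposition \ref{step}, whose proof occupies Sections \ref{twisting} and \ref{cocycle}.

Let $F$ be the free group on $a,t$. We call its elements \emph{words} and denote their length by $|g|$. Let $\chi:F\to\Z$ be the exponent sum of $t$, and set
$$F_0=\ker\chi,\qquad a_i=t^iat^{-i},\qquad F(L)=\langle a_i:|i|\le L\rangle .$$
A word of $F_0$ of length at most $L$ lies in $F(L)$. Homomorphisms defined on a quotient of $F$ will be applied to words without comment. A quotient $G$ of $F$ is \emph{admissible} if $\chi$ factors through $G$ and the image of $F_0$ is infinite and locally finite. It is \emph{good} if moreover it is residually finite and has no nontrivial finite normal subgroup. The lamplighter group $(\Z/2\Z)\wr\Z$ is good.

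\begin{lemma}\label{limit}
1) In an admissible group the $2^n$ words $a_0^{\eps_0}\cdots a_{n-1}^{\eps_{n-1}}$, $\eps_i\in\{0,1\}$, have distinct images. They have length at most $3n$, so admissible groups have exponential word growth.

2) Let $L_1<L_2<\cdots$, and let $G_1,G_2,\dots$ be admissible groups such that the same words of $F(L_s)$ are trivial in $G_s$ and in $G_{s+1}$. Let $G$ be the quotient of $F$ by the words which are trivial in $G_s$ for all large $s$. Then $G$ is admissible, and the same words of $F(L_s)$ are trivial in $G_s$ and in $G$.
\end{lemma}

\begin{lemma}\label{lower}
The conjugacy growth of an infinite finitely generated elementary amenable group is at least linear.
\end{lemma}

A \emph{subshift} $X$ is a closed set of bi-infinite sequences over a finite alphabet with $TX=X$, where $(Tx)_i=x_{i+1}$. For a finite group $Q$, let $C(X,Q)$ be the group of locally constant maps $X\to Q$. It is locally finite, and contains $Q$ as the subgroup of constants. Set
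$$Q[X]=C(X,Q)\rtimes\langle\sigma\rangle,\qquad \sigma u\sigma^{-1}=u\circ T,$$
where $\langle\sigma\rangle$ is infinite cyclic. For $h=u\sigma^k$ we write $h(x)=u(x)$, so that $(hh')(x)=h(x)h'(T^kx)$. A \emph{periodic quotient} of $Q[X]$ is a finite quotient $C(Y,Q)\rtimes\Z/m\Z$ obtained by restriction to a finite $T$-orbit $Y\subset X$, with $|Y|$ dividing $m$.

If $P$ is a finite group, we call a finite $P$-set $\Lambda$ \emph{ample} if it has at least three free orbits. We then view $P$ as a group of permutation matrices in the nonabelian simple group $\GL(\F_2^\Lambda)$.

\begin{proposition}\label{step}
Let $G$ be good and $L\ge1$. There is an integer $\ell\ge L$ such that the $\ell$-ball of $G$ contains the image of $F(L)$ and the following holds.

Let $\pi:G\to P$ be a finite quotient which is injective on the $\ell$-ball, $\Lambda$ an ample $P$-set, $S=\GL(\F_2^\Lambda)$, and $p>\ell$ a prime not dividing $|S|$. Then there is a finite group $Q$, mapping onto $S$ with kernel an elementary abelian $p$-group, such that for every $D\ge\ell$ there are a subshift $X$ and an epimorphism $\theta:F\to Q[X]$, with $\theta(F_0)=C(X,Q)$, having the properties below. We write $\bar\theta:F\to S[X]$ for the induced map.
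\begin{enumerate}
\item[(a)] $Q[X]$ is good, and each of its finite subsets injects into a periodic quotient.
\item[(b)] If $g\in F(L)$, then $\theta(g)$ is a constant, $\bar\theta(g)=\pi(g)$, and $\theta(g)=1$ if and only if $g$ is trivial in $G$.
\item[(c)] If $|g|\le D$ and $\chi(g)=k\ne0$, then $\theta(g)$ is conjugate to $\sigma^k$.
\item[(d)] For each $x\in X$ there is an elementary abelian $2$-group $U\le S$, normalized by $P$ and with $U\cap P=1$, such that $\bar\theta(g)(x)\in U\pi(g)$ whenever $|g|\le D$.
\item[(e)] Let $n\ge\ell$ and let $\pi':Q[X]\to P'$ be a periodic quotient which is injective on the $24pn$-ball. Then $P'$ has at least $8^n$ pairwise nonconjugate subgroups of order $p$ which are maximal among the cyclic subgroups of $\pi'(F_0)$ and have the form $\langle\pi'(w)\rangle$ with $w\in F_0$, $|w|\le25n$.
\end{enumerate}
\end{proposition}

The essential point is that $Q$ does not depend on $D$. Part (e) is not needed for Theorem \ref{linear}.

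Both theorems are proved by iterating the proposition. Start from $G_1=(\Z/2\Z)\wr\Z$ and $L_1=1$. Given $G_s$ and $L_s$, let $\ell_s$ be the integer provided by the proposition, and choose, in this order:
\begin{itemize}
\item a finite quotient $\pi_s:G_s\to P_s$, injective on the $\ell_s$-ball, and periodic if $s\ge2$;
\item an ample $P_s$-set $\Lambda_s$, which gives $S_s=\GL(\F_2^{\Lambda_s})$;
\item a prime $p_s>\ell_s$ not dividing $|S_s|$ and larger than the previous ones, which gives $Q_s$;
\item an integer $D_s\ge\ell_s$, which gives $\theta_s:F\to G_{s+1}=Q_s[X_s]$;
\item an integer $L_{s+1}>D_s$ so large that $\theta_s(F(L_{s+1}))$ contains $Q_s$ and that, for each $g$ with $|g|\le D_s$ and $\chi(g)=k\neq0$, some word $hgh^{-1}t^{-k}$ lying in $F(L_{s+1})$ is trivial in $G_{s+1}$.
\end{itemize}
The last choice is possible by (c). By (b), Lemma \ref{limit} yields an admissible limit group $G=N\rtimes\Z$, generated by $\Sigma=\{a,t\}$. It has the following three properties, whatever the choices.

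\smallskip
\noindent(A) \emph{Every coset of $N$ other than $N$ is a conjugacy class. Exactly $2n$ of these meet the $n$-ball.} This is ensured by the choice of $L_{s+1}$.

\smallskip
\noindent(B) \emph{If two tuples of words of $F(L_s)$ have $S_s$-conjugate images under $\pi_s$, then their images in $N$ are conjugate in $N$.} Indeed, by (b) their images in $Q_s$ generate subgroups of order prime to $p_s$, and they are conjugate modulo a normal $p_s$-subgroup. By the Schur--Zassenhaus theorem they are conjugate in $Q_s$. The relations expressing this lie in $F(L_{s+1})$, so they hold in $G$.

\smallskip
\noindent(C) \emph{If $g$ is a power of a word of $F_0$ of length at most $D_s$, then its order in $G$ is $d\cdot\ord\pi_s(g)$ for some divisor $d$ of $2p_s$.} Indeed, this order can be computed in $G_{s+1}$. The relation $\bar\theta_s(g)(x)\in U\pi_s(g)$ of (d) passes to powers, and shows that $\bar\theta_s(g)(x)$ has order $\ord\pi_s(g)$ or twice that.

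\smallskip
For $s\ge2$ the order of $\pi_s(g)$ divides $|Q_{s-1}|$. So by (C),
\begin{equation}\label{orders}
\#\{\ord_G(g): g\in F_0,\ |g|\le D_s\}\le 4|Q_{s-1}|.
\end{equation}

\begin{proof}[{\bf Proof of Theorem \ref{linear}}]
Let $\Lambda_s$ consist of three free orbits, and take $D_s$ so large that $\eta(n)\ge4|Q_s|$ for all $n\ge D_s$. Two embeddings of a finite group into $N$ land in the image of some $F(L_s)$. They define two free actions on $\Lambda_s$, which are conjugate by a permutation, so by (B) the embeddings are conjugate in $N$. Moreover $N$ contains $Q_s$, which contains a copy of $S_s$ by the Schur--Zassenhaus theorem, and $|\Lambda_s|\to\infty$. Hence $N$ is Hall's group. Assertion (2) is (A). Finally, if $D_{s-1}\le n\le D_s$, then by \eqref{orders} at most $4|Q_{s-1}|\le\eta(n)$ conjugacy classes contained in $N$ meet the $n$-ball.
\end{proof}

For Theorem \ref{main} we keep about $f(n)$ words of length about $n$ pairwise nonconjugate, by giving them different numbers of fixed points in $\Lambda_s$. Roots of these words would multiply the count by an unbounded factor. The maximality in (e) postpones their appearance until they are negligible.

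\begin{proof}[{\bf Proof of Theorem \ref{main}}]
Clearly (2) implies (1), and (1) implies (3) by Lemma \ref{lower}. Assume (3). Replacing $f(n)$ by the equivalent function $\max(n,\min(f(n),2^n))$, we may suppose that $n\le f(n)\le2^n$.

\smallskip
\emph{The choices.} For $s\ge2$, take $\pi_s$ injective on a ball so large that property (e) of $G_s$ applies to all $n\in[\ell_{s-1},\ell_s]$. We build a list of \emph{special words of generation $s$}. For $n=\ell_{s-1},\dots,\ell_s$ in turn, enlarge the list to exactly $f(n)$ words by adding words $w$ as in (e), with $|w|\le25n$. We require that $\langle\pi_s(w)\rangle$ is not conjugate to $\langle\pi_s(g)\rangle$ for any other word $g$ of the list, nor for any word $g$ of length at most $n$. This is possible since $2^n+2\cdot3^n\le8^n$. As $f$ is nondecreasing, we obtain:
\begin{enumerate}
\item[(i)] for every $n$, at most $f(n)$ special words $w$ of generation $s$ have $\langle\pi_s(w)\rangle$ conjugate to some $\langle\pi_s(g)\rangle$ with $|g|\le n$.
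\end{enumerate}
There are no special words of generation $1$. Let $\nu_s$ be the number of special words of generation at most $s$. Once $Q_s$ is known, we shall take
\begin{equation}\label{D}
D_s\ge\max\big(25\ell_s,\ 2^{\nu_s}|Q_s|\big).
\end{equation}

Let $w$ be special of generation $h\le s$. Then $p_{h-1}$ divides the order of $\pi_s(w)$. This is clear for $s=h$. For $s>h$ we have $w\in F(L_{h+1})$, so this order is that of $\theta_h(w)$, which is a multiple of $\ord\pi_h(w)$ by (d). Let $C_s(w)$ be the subgroup of order $p_{h-1}$ of $\langle\pi_s(w)\rangle$. For $g\in F_0$, let $I_s(g)$ be the set of special words $w$ of generation at most $s$ such that $C_s(w)$ is conjugate in $P_s$ to a subgroup of $\langle\pi_s(g)\rangle$.

Let $C_1,\dots,C_m$ represent the conjugacy classes of the subgroups $C_s(w)$. Let $\Lambda_s$ consist of three free orbits and of copies of the sets $P_s/C_j$. A nontrivial subgroup fixes a point of $P_s/C_j$ if and only if it is conjugate to $C_j$. So we can, and do, choose the multiplicities in such a way that the numbers of fixed points of $C_1,\dots,C_m$ in $\Lambda_s$ are positive and distinct. This completes the choices, and we claim:
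\begin{enumerate}
\item[(ii)] for $g\in F(L_s)$, the pair $(\ord_G(g),I_s(g))$ determines the conjugacy class of $g$ in $G$;
\item[(iii)] if $g\in F_0$, $|g|\le D_s$, and $w\in I_{s+1}(g)$ has generation at most $s$, then $w\in I_s(g)$.
\end{enumerate}
The pair in (ii) determines the number of fixed points in $\Lambda_s$ of every power of $\pi_s(g)$, hence the cycle type of $\pi_s(g)$. So (ii) follows from (B).

For (iii), let $q=|C_s(w)|$, an odd prime different from $p_s$. There are powers $g'$ of $g$ and $w'$ of $w$ whose images in $P_{s+1}$ are conjugate and of order $q$. They have order $q$ in $G_{s+1}$ and in $G$, hence in $P_s$ by (C). Since $P_{s+1}$ is a periodic quotient, there are $x,x'\in X_s$ such that $\bar\theta_s(g')(x)$ and $\bar\theta_s(w')(x')$ are conjugate in $S_s$. By (d), the first of these generates a Sylow $q$-subgroup of a group $U\langle\pi_s(g')\rangle$, that is, a conjugate of $\langle\pi_s(g')\rangle$. The same applies to $w'$, so $\langle\pi_s(g')\rangle$ and $C_s(w)$ are conjugate in $S_s$. Now a permutation group of order $q$ with $j$ fixed points in $\Lambda_s$ has a fixed subspace of dimension $j+(|\Lambda_s|-j)/q$ in $\F_2^{\Lambda_s}$. Our two subgroups therefore have the same number of fixed points, and so they are conjugate in $P_s$. This proves (iii).

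\smallskip
\emph{The lower bound.} Let $w\ne w'$ be special of generation $h$. Then $w\notin I_h(w')$, so by (iii) $w\notin I_s(w')$ for all $s\ge h$, whereas $w\in I_s(w)$. Hence $w$ and $w'$ are not conjugate in $G_s$ for any $s\ge h$, and therefore not in $G$. This shows that $c_{G,\Sigma}(25n)\ge f(n)$ for all $n\ge\ell_1$.

\smallskip
\emph{The upper bound.} Let $s\ge2$ and $L_s<n\le L_{s+1}$. By (ii) it suffices to count the pairs $(\ord_G(g),I_{s+1}(g))$ with $g\in F_0$ and $|g|\le n$.

Suppose that $I_{s+1}(g)$ contains a word $w$ of generation $s+1$. By the maximality in (e), $\langle\pi_{s+1}(g)\rangle$ is conjugate to $\langle\pi_{s+1}(w)\rangle$. So $w$ determines the pair, and by (i) there are at most $f(n)$ such pairs. From now on, suppose that $I_{s+1}(g)$ contains no word of generation $s+1$.

The order of $g$ divides $|Q_s|$, so there are at most $2^{\nu_s}|Q_s|$ remaining pairs. If $n>D_s$, this is less than $n$ by \eqref{D}.

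If $n\le D_s$, then $I_{s+1}(g)\subset I_s(g)$ by (iii). Suppose that $I_{s+1}(g)$ contains a word $w$ of generation $s$. By maximality again, $\langle\pi_s(g)\rangle$ is conjugate to $\langle\pi_s(w)\rangle$. Hence $I_{s+1}(g)=\{w\}$, and by (C) there are at most four possibilities for the order of $g$. By (i) this gives at most $4f(n)$ pairs. Otherwise $I_{s+1}(g)$ consists of words of generation at most $s-1$, and by \eqref{orders} and \eqref{D} the number of pairs is at most $4\cdot2^{\nu_{s-1}}|Q_{s-1}|\le4D_{s-1}\le4n$.

Adding the $2n$ classes of (A), we get $c_{G,\Sigma}(n)\le5f(n)+6n\le11f(n)$. Thus $c_{G,\Sigma}$ is equivalent to $f$. Since $G$ is admissible, (2) holds.
\end{proof}

\section{General facts regarding limits and growth}\label{general}

We first note that in an admissible group, for all $i\le j$,
\begin{equation}\label{new}
a_i\notin\langle a_{i+1},\dots,a_j\rangle\quad\text{and}\quad a_j\notin\langle a_i,\dots,a_{j-1}\rangle .
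\end{equation}
Otherwise conjugation by $t^{-1}$ or by $t$ would map the finite subgroup in question into itself. That subgroup would then contain every $a_k$, and the image of $F_0$ would be finite.

\begin{proof}[Proof of Lemma \ref{limit}]
If two of the words in 1) had the same image, cancelling their common beginning would contradict \eqref{new}. The bound on the length follows by writing them as $a^{\eps_0}ta^{\eps_1}t\cdots a^{\eps_{n-1}}t\cdot t^{-n}$.

In 2), a word of $F(L_s)$ is trivial in all of $G_s,G_{s+1},\dots$ or in none of them, which gives the last assertion. So the image of $F(L_s)$ in $G$ is finite, and by 1) it has at least $2^{L_s}$ elements. Finally all relations of $G$ lie in $F_0$, so $G$ is admissible.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lower}]
This is a standard observation. Consider the groups in which every infinite finitely generated subgroup has a finite index subgroup mapping onto $\Z$. This class contains the finite and the abelian groups, and is closed under extensions and directed unions. By Chou \cite{Chou}, such a class contains all elementary amenable groups. So the given group $G$ has a finite index subgroup $H$ mapping onto $\Z$. Thus $n\preceq c_H$, and $c_H\preceq c_G$ by \cite[Lemma 3.1]{BC}.
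\end{proof}

\section{The twisting argument}\label{twisting}

The first lemma constructs the subshift. Its alphabet is a subset $Z\cup\{1\}$ of a finite group, and a \emph{defect} of a sequence $x$ is a position $i$ with $x_i\ne1$.

\begin{lemma}\label{twist}
Let $Q$ be a finite group and $W$ an abelian normal subgroup. Suppose that $S=Q/W$ is nonabelian simple, has order prime to $|W|$, and fixes no nontrivial element of $W$. Let $\alpha\in Q\smallsetminus W$, $\tau\in Q$ and $Z\subset Q\smallsetminus\{1\}$ be such that $Q=\langle\alpha,\tau,Z\rangle$ and $\langle\alpha,\tau\rangle W\ne Q$. Then for every $D\ge1$ there is a nonempty subshift $X\subset(Z\cup\{1\})^{\Z}$ with the following properties.
\begin{enumerate}
\item $X$ has no isolated point, and for each $n$ some periodic point of $X$ contains all the strings of length $n$ occurring in $X$. Distinct defects of a point $x\in X$ are more than $2D$ apart, and $x$ is determined by its set of defects.
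\item Let $\zeta(x)=x_0$. The homomorphism $\theta:F\to Q[X]$ given by $\theta(a)=\alpha$ and $\theta(t)=\tau\zeta\sigma$ maps $F_0$ onto $C(X,Q)$, and so is surjective.
\item If $|g|\le D$ and $\chi(g)=k\ne0$, then $\theta(g)$ is conjugate to $\sigma^k$.
\end{enumerate}
\end{lemma}

Observe that $\theta(g)(x)$ is obtained from the word $g$ by replacing each letter $a^{\pm1}$ by $\alpha^{\pm1}$ and each letter $t^{\pm1}$ by some $(\tau x_i)^{\pm1}$ with $-|g|\le i<|g|$. In particular, for $k\ge0$,
\begin{equation}\label{transport}
\theta(t^k)(x)=\tau x_0\cdots\tau x_{k-1},\qquad \theta(t^{-k})(x)=(\tau x_{-k}\cdots\tau x_{-1})^{-1}.
\end{equation}

\begin{proof}
The finite group $\langle\tau,Z\rangle$ is generated as a monoid by $\tau$ and the elements $\tau z\tau^{2D}$, $z\in Z$. So by concatenating strings $1$ and $z1^{2D}$ we can form a string $\kappa=z_0\cdots z_{\lambda-1}$, containing a defect, whose partial products $\tau z_0\cdots\tau z_{k-1}$ ($0\le k\le\lambda$) exhaust $\langle\tau,Z\rangle$. Appending $1$'s, we may assume that $D!$ divides $\lambda$. Put $e=|Q|$ and
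$$\kappa_j=\kappa\,1^{10j\lambda}\quad(j=1,2,3),\qquad \beta_1=\kappa_1^e\kappa_3^e,\qquad\beta_2=\kappa_2^e\kappa_3^e,$$
where exponents denote repetition of strings. Let $X$ be the set of all bi-infinite concatenations of the \emph{blocks} $\beta_1,\beta_2$, with the origin placed anywhere.

(1) Let $K(x)$ be the set of positions at which the copies of $\kappa$ in such a concatenation begin. Its elements are at least $11\lambda$ apart. Hence $K(x)$, and with it $x$, can be recovered from $K(x)+J$ for any fixed nonempty set of integers $J\subset(-\lambda,\lambda)$. The set of defects has this form. The other assertions of (1) are clear. Note also that a block begins exactly where $\kappa_3$ is followed by $\kappa_1$ or $\kappa_2$, so the decomposition into blocks is unique and can be read locally.

(2) For $x\in X$, the map $\rho_x(g)=\theta(g)(x)$ is a homomorphism $F_0\to Q$, and
$$\rho_x(t^igt^{-i})=h\,\rho_{T^ix}(g)\,h^{-1},\qquad h=\theta(t^i)(x).$$
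If $i\in K(x)$, then by \eqref{transport} the group $\rho_x\langle a_i,\dots,a_{i+\lambda}\rangle$ is the normal closure of $\alpha$ in $Q$. This normal closure maps onto $S$, so it contains $[W,Q]=W$ and equals $Q$. In particular $\rho_x$ is surjective. If instead $x$ has no defect in $[i,i+\lambda)$, the same group lies in a conjugate of $\langle\alpha,\tau\rangle$ and does not map onto $S$.

Whether this group maps onto $S$ depends only on the string $x_i\cdots x_{i+\lambda-1}$. So the set of $i$ for which it does is $K(x)+J$, where $0\in J\subset(-\lambda,\lambda)$ and $J$ is independent of $x$. It follows that the kernel of the induced map $\bar\rho_x:F_0\to S$ determines $x$. As $S$ is simple, $(\bar\rho_x,\bar\rho_{x'})$ maps $F_0$ onto $S\times S$ whenever $x\ne x'$.

Let $H=\theta(F_0)$, let $\bar H$ be its image in $C(X,S)$, and let $u\in C(X,S)$. There are a clopen partition $O_1,\dots,O_m$ of $X$, with $m\ge2$, and elements $h_j\in\bar H$ such that $u=h_j$ on $O_j$. By compactness, some finitely generated subgroup $H_1\le\bar H$ contains the $h_j$ and maps onto $S\times S$ at every pair of points lying in different parts. Being a subdirect product of finitely many copies of $S$, the group $H_1$ is a direct product of diagonal copies of $S$ with disjoint supports. Each of these supports lies in a single $O_j$. Hence $u\in H_1$, and we have shown that $\bar H=C(X,S)$.

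Consequently $M=H\cap C(X,W)$ is a $C(X,S)$-module. It contains the $|S|$-th power of every element of $H$, so it maps onto $W$ at every point. If $O$ is clopen and $s\in S$, let $s_O$ be equal to $s$ on $O$ and to $1$ elsewhere. Since $S$ has no nonzero fixed vector in $W$, for $v\in M$ the element $v-|S|^{-1}\sum_{s}s_Ov$ of $M$ is equal to $v$ on $O$ and to $0$ elsewhere. Therefore $M=C(X,W)$ and $H=C(X,Q)$.

(3) Replacing $g$ by its inverse, we may assume that $k>0$. Write $\theta(g)=u\sigma^k$. Fix a block of $x$ and a residue class modulo $k$, and consider the product of the $u(T^ix)$, in increasing order, over the positions $i$ of the block which lie in this class. The element $u(T^ix)$ depends only on the entries of $x$ within distance $D$ of $i$. Every copy of $\kappa_j$ has length divisible by $k$, is preceded by $1^D$, and is followed by $\kappa$. So the product has the form $q_1^eq_2^e$ with $q_1,q_2\in Q$, and it is trivial.

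Now let $m\ge0$ be maximal such that the position $-mk$ lies in the block of $x$ containing $0$, and put
$$b(x)=u(T^{-mk}x)\cdots u(T^{-2k}x)\,u(T^{-k}x).$$
This function is locally constant and satisfies $b(x)u(x)=b(T^kx)$. Indeed this is the definition if $0$ and $k$ lie in the same block, and otherwise both sides are trivial. Hence $b\,\theta(g)\,b^{-1}=\sigma^k$.
\end{proof}

The second lemma provides the twists. Together they generate a simple group, although a single one at most doubles the order of an element.

\begin{lemma}\label{transvections}
Let $P$ be a finite group, $V\le P$ a subgroup with $\bigcap_{g\in P}gVg^{-1}=1$, $\Lambda$ an ample $P$-set and $S=\GL(\F_2^\Lambda)$. There is a nonempty set $Z\subset S\smallsetminus\{1\}$ centralizing $V$ such that $S=\langle P,Z\rangle$, and such that each $z\in Z$ lies in an elementary abelian $2$-group $U_z$ normalized by $P$ with $U_z\cap P=1$.
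\end{lemma}

\begin{proof}
Write $\F_2^\Lambda=M_0\oplus M_1\oplus M_2\oplus M_3$, where $M_1,M_2,M_3$ are copies of $\F_2[P]$ and $M_0$ is a permutation module, possibly zero. For $i\neq j$, the group $1+\Hom(M_i,M_j)$ is elementary abelian, is normalized by $P$, and meets $P$ trivially. Let $Z$ consist of all $1+\psi$, where $\psi:M_i\to M_j$ is nonzero and $V$-equivariant and $i\ne j$.

Let $R_{ij}$ be the set of $\psi\in\Hom(M_i,M_j)$ with $1+\psi\in\langle P,Z\rangle$. It is a subspace stable under conjugation by $P$, and taking commutators shows that $R_{jk}\circ R_{ij}\subset R_{ik}$ for distinct $i,j,k$. For $i,j\ge1$ it contains the identity map of $\F_2[P]$, so these six spaces are all equal to one subalgebra $R$ of $\End(\F_2[P])$.

The algebra $R$ contains the right translations. It contains the coordinate projection onto the span of $Vg^{-1}$, hence also its conjugate by $g$, the projection onto the span of $gVg^{-1}$. The product of the latter over all $g\in P$ is the projection $\psi_1$ onto the basis vector $1$. Hence $R=\End(\F_2[P])$.

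Finally, if $\xi$ is a basis vector of $M_0$, the map $\F_2[P]\to M_0$, $g\mapsto g\xi$, and its transpose are $P$-equivariant. Composing them with $\psi_1$ and with right translations shows that $R_{i0}$ and $R_{0i}$ contain all matrix units. So $R_{ij}=\Hom(M_i,M_j)$ for all $i\ne j$. Taking commutators once more, we see that $\langle P,Z\rangle$ contains all elementary matrices.
\end{proof}

\section{The cocycle argument}\label{cocycle}

It remains to prove Proposition \ref{step}. Fix a good group $G$ and $L\ge1$, and consider the finite subgroup $E=\langle a_i:-L<i\le L\rangle$ of $G$. Let $\delta:F\to\Z[G/E]$ be defined by
$$\delta(a)=0,\qquad\delta(t)=[E],\qquad\delta(gh)=\delta(g)+g\,\delta(h).$$
Thus $\delta(g)$ has a term $[hE]$ for each prefix $ht$ of $g$, and a term $-[ht^{-1}E]$ for each prefix $ht^{-1}$. The sum of its coefficients is $\chi(g)$. The words required in (e) will be built from the following relation.

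\begin{lemma}\label{relator}
There is a word $r$, trivial in $G$, such that $\delta(r)$ has trivial stabilizer in $G$ and $\chi$ takes both values $0$ and $1$ on the support of $\delta(r)$.
\end{lemma}

\begin{proof}
We have $\delta(tgt^{-1})=(1-tgt^{-1})[E]+t\,\delta(g)$. Hence $\delta(a_{i+1})=t\,\delta(a_i)$ for $-L\le i<L$, and $\delta$ vanishes on $F(L)$. Consequently $\delta(g')=(1-g')[E]$ for $g'\in tF(L)t^{-1}$.

Let $V$ be the image of $F(L)$ in $G$, let $V'=tVt^{-1}$, and let $H=\langle V,V'\rangle$, a finite group. By \eqref{new}, $E$ is a proper subgroup of both $V$ and $V'$. So in the finite bipartite graph with vertex set $H/V\sqcup H/V'$ and edge set $H/E$, all degrees are at least $2$. This graph therefore has a simple cycle, which we may translate so that it contains the edge $E$. We can write its successive edges as $g_1E,\dots,g_{2m}E$, where
$$g_0=g_{2m}=1,\qquad g_{2j-1}=g_{2j-2}v_j,\qquad g_{2j}=g_{2j-1}v'_j,$$
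with $v_j\in V$ and $v'_j\in V'$. Lift $v_j$ to $F(L)$ and $v_j'$ to $tF(L)t^{-1}$, and put $r_0=v_1v'_1\cdots v_mv'_m$. This word is trivial in $G$, and
$$\delta(r_0)=\sum_{j=1}^m\big([g_{2j-1}E]-[g_{2j}E]\big)$$
is nonzero, has coefficients in $\{0,\pm1\}$, and is supported where $\chi=0$.

The stabilizer of $\delta(r_0)$ is finite, and $G$ has no nontrivial finite normal subgroup. So there are words $\gamma_0=1,\gamma_1=t,\gamma_2,\dots,\gamma_k$ such that only the identity fixes all the vectors $\gamma_j\delta(r_0)$. Let $r=\prod_j\gamma_jr_0^{3^j}\gamma_j^{-1}$, so that $\delta(r)=\sum_j3^j\gamma_j\delta(r_0)$. Expansions in base $3$ with digits $0,\pm1$ are unique. Hence an element fixing $\delta(r)$ fixes every $\gamma_j\delta(r_0)$, and the support of $\delta(r)$ is the union of their supports.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{step}}]
Take $r$ as in Lemma \ref{relator} and put $\omega=\delta(r)$. Let $A$ be the largest absolute value of a coefficient of $\omega$, and let $B=2A+1$. Let $L'=\max(L,2|r|)$ and let $V^*$ be the image of $F(L')$ in $G$. Choose $\ell\ge\max(L,B^2|r|)$ such that the $\ell$-ball contains $V^*$ and every quotient $\pi:G\to P$ injective on this ball has the following two properties:
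\begin{itemize}
\item the conjugates of $\pi(V^*)$ intersect trivially;
\item the support of $\omega$ injects into $P/\pi(E)$, and the image of $\omega$ in $\Z[P/\pi(E)]$ has trivial stabilizer in $P$.
\end{itemize}
The first holds for large $\ell$ because finitely many conjugates of $V^*$ already intersect trivially in $G$. For the second, an element of the stabilizer has the form $\pi(\gamma)$, where $\gamma$ carries one point of the support of $\omega$ to another. There are finitely many such $\gamma$, and if $\ell$ is large, then $\gamma\omega$ and $\omega$ have different images for each of them other than $1$.

Now let $\pi$, $\Lambda$ and $p$ be as in the statement, and let $Z$ be given by Lemma \ref{transvections} for the subgroup $\pi(V^*)$. Let $\widetilde W$ be the quotient of the $S$-module $\F_p[S/\pi(E)]$ by the constant vectors, and let $y\in\widetilde W$ be the class of the base coset. As $p$ does not divide $|S|$, the module $\widetilde W$ has no nonzero fixed vector, and the vectors of coefficient sum zero inject into it. Inside $\widetilde W\rtimes S$, put
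$$\alpha=\pi(a),\qquad\tau=y\,\pi(t),\qquad Q=\langle\alpha,\tau,Z\rangle,\qquad W=Q\cap\widetilde W.$$
Then $Q/W=S$, while $\langle\alpha,\tau\rangle$ maps onto $P\ne S$. For $D\ge\ell$, let $X$ and $\theta$ be given by Lemma \ref{twist}. Property (c) is part of that lemma.

\smallskip
(a) The group $Q[X]$ is admissible since $X$ is infinite, and the assertion about periodic quotients follows from Lemma \ref{twist}(1). As $Q$ has trivial centre and $X$ has no isolated point, every nontrivial element of $C(X,Q)$ has infinitely many conjugates. So there is no nontrivial finite normal subgroup.

\smallskip
(b) For $|i|\le L'$, the constant $\pi(a_i)$ commutes with $\zeta$, so in $(\widetilde W\rtimes S)[X]$ we have
$$\theta(t)\,\pi(a_i)\,\theta(t)^{-1}=y\,\pi(a_{i+1})\,y^{-1}.$$
If $-L\le i<L$, then $\pi(a_{i+1})\in\pi(E)$ commutes with $y$. By induction in both directions from $i=0$, we find that $\theta=\pi$ on $F(L)$ and that
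\begin{equation}\label{constant}
\bar\theta=\pi\quad\text{on }F(L').
\end{equation}

\smallskip
(d) A point $x$ has at most one defect in $[-D,D)$. Take $U=U_z$ if there is one and its entry is $z$, and $U=1$ otherwise.

\smallskip
(e) Represent each coset $\xi$ in the support of $\omega$ by a prefix $h_\xi$ of $r$, and for $x\in X$ put
$$\omega_x=\sum_\xi\omega(\xi)\,\big[\bar\theta(h_\xi)(x)\,\pi(E)\big]\in\Z[S/\pi(E)].$$
By \eqref{constant} we have $\bar\theta(r)=1$, so $\theta(r)(x)\in W$. Multiplying out in $\widetilde W\rtimes S$, we see that this vector has a term $\bar\theta(h)(x)y$ for each prefix $ht$ of $r$, and a term $-\bar\theta(ht^{-1})(x)y$ for each prefix $ht^{-1}$. If two prefixes $h,h'$ represent the same coset of $E$, then $\bar\theta(h^{-1}h')$ is a constant in $\pi(E)$, again by \eqref{constant}. Collecting terms, we conclude that $\theta(r)(x)$ is the class of $\omega_x$.

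\smallskip
\emph{Claim 1. The coefficients of $\omega_x$ lie in $[-A,A]$, and its stabilizer in $S$ is trivial.}

With $U$ as in (d), the points $\bar\theta(h_\xi)(x)\pi(E)$ lie in $UP/\pi(E)$ and project to the distinct points $\pi(h_\xi E)$ of $P/\pi(E)$. This gives the first assertion, and shows that $\omega_x$ projects to the image of $\omega$. An element fixing $\omega_x$ lies in $UP$ and has trivial image in $P$, so it lies in $U$. It then fixes every point of the support, and is trivial because $U$ acts freely on $UP/\pi(E)$.

\smallskip
\emph{Claim 2. If $\omega_{T^{i+k}x}\in S\,\omega_{T^ix}$ for all $i\in\Z$, then $T^kx=x$.}

Let $k_-\le0<k_+$ be the extreme values of $\chi$ on the support of $\omega$. Write $h_\xi=vt^j$ with $j=\chi(h_\xi)$ and $v\in F(L')$, so that $\bar\theta(h_\xi)(x)=\pi(v)\,\bar\theta(t^j)(x)$. At most one defect occurs in the formula \eqref{transport} for $\theta(t^j)(x)$, and $Z\cap P=\emptyset$. So this element lies in $P$ exactly when no defect occurs there. As $j=0$ for some $\xi$, it follows that the support of $\omega_x$ maps to a single point of $S/P$ if and only if $x$ has no defect in $[k_-,k_+)$. The former condition depends only on the $S$-orbit of $\omega_x$. The hypothesis thus implies that the set of $i$ such that $x$ has a defect in $i+[k_-,k_+)$ is invariant under translation by $k$. Since defects are more than $2D$ apart and $k_+-k_-\le D$, the set of defects is invariant too. The claim follows from Lemma \ref{twist}(1).

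\smallskip
Let $n\ge\ell$. Let $g$ range over the $2^{4n}$ words $a_0^{\eps_0}\cdots a_{4n-1}^{\eps_{4n-1}}$, and put
$$w_g=r^B\,g\,r\,g^{-1},\qquad\text{so that}\quad |w_g|\le(B+1)|r|+24n\le25n.$$
Then $\theta(w_g)(x)$ is the class of the integer vector
\begin{equation}\label{vector}
B\,\omega_x+\bar\theta(g)(x)\,\omega_x .
\end{equation}
Its coefficients have sum zero and absolute value less than $B^2/2<p/2$, so it is determined by its class in $\widetilde W$. It determines its two summands in turn, by expansion in base $B$ with digits in $[-A,A]$. In particular $\theta(w_g)(x)\neq0$, and an equality $s\cdot\theta(w_g)(x)=\theta(w_{g'})(x')$ with $s\in S$ implies
\begin{equation}\label{decode}
s\,\omega_x=\omega_{x'}\quad\text{and}\quad s\,\bar\theta(g)(x)\,\omega_x=\bar\theta(g')(x')\,\omega_{x'}.
\end{equation}

Let $P'=C(Y,Q)\rtimes\Z/m\Z$ be as in (e). Each $\pi'(w_g)$ has order $p$. Suppose that $u\sigma^k\in P'$ conjugates $\pi'(w_g)$ to $\pi'(w_{g'})$, and let $\bar u$ be the image of $u$ in $C(Y,S)$. By \eqref{decode}, $\bar u(x)\,\omega_{T^kx}=\omega_x$ for all $x\in Y$. So $T^k$ is the identity on $Y$ by Claim 2, and $\bar u=1$ by Claim 1. Taking $g=g'$, we see that the centralizer of $\pi'(w_g)$ in $\pi'(F_0)=C(Y,Q)$ has exponent $p$. Thus $\langle\pi'(w_g)\rangle$ is a maximal cyclic subgroup of $\pi'(F_0)$.

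In general, \eqref{decode} and Claim 1 give $\bar\theta(g)=\bar\theta(g')$ on $Y$. The word $(g^{-1}g')^p$ is then trivial in $P'$, hence in $Q[X]$, as its length is at most $24pn$. Since $p$ does not divide $|S|$, we get $\bar\theta(g)=\bar\theta(g')$. Therefore $g=g'$, by Lemma \ref{limit} applied to the admissible group $S[X]$. So the $2^{4n}$ elements $\pi'(w_g)$ are pairwise nonconjugate.

Finally, fix $g$, a point $x\in Y$ and a nonzero coefficient $\mu$ of \eqref{vector}. If $\pi'(w_g)^j$ is conjugate to some $\pi'(w_{g'})$, then $j\mu$ is congruent modulo $p$ to an integer of absolute value less than $B^2/2$. This leaves at most $B^2$ values of $j$ modulo $p$, and each of them accounts for at most one $g'$. The subgroups $\langle\pi'(w_g)\rangle$ therefore fall into at least $2^{4n}/B^2$ conjugacy classes, and this is at least $8^n$ because $B^2\le\ell\le n$.
\end{proof}

\end{document}
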